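\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The fourth-order NLS at the critical regularity]{Global well-posedness and scattering at the critical regularity for the defocusing fourth-order Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing fourth-order nonlinear Schr\"odinger equation (FNLS) $iu_t+\Delta^2u+|u|^pu=0$ in dimension $d\geq3$, for every even integer $p$ with $0<s_c:=\frac d2-\frac4p<2$. We prove that all data in the critical space $\dot H^{s_c}(\R^d)$ generate global solutions, and that all data in $H^{s_c}(\R^d)$ scatter. No smallness, symmetry or a priori bound on the critical norm is assumed. The main tool is an almost conservation law for a truncation of the solution in \emph{time} frequency. It holds for exponentially long times, because the solution is analytic in time up to radiation. The square summability of the Littlewood--Paley pieces of the data then supplies the logarithm needed at the critical regularity. Scattering follows from an interaction Morawetz estimate with a nearly isotropic weight.
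\end{abstract}
\maketitle

\section{Introduction}

We study the Cauchy problem for the defocusing fourth-order Schr\"odinger equation (FNLS)
\begin{equation}\label{eq}
\begin{cases}
iu_t+\Delta^2u+f(u)=0,\qquad (t,x)\in\R\times\R^d,\quad d\geq3,\\
u(0)=u_0\in\dot H^{s_c}(\R^d),
\end{cases}
\end{equation}
where $f(u)=|u|^pu$ and $s_c=\frac d2-\frac4p$. Solutions in $H^2$ conserve the mass $\|u\|_2^2$ and the energy
\[
E(u)=\frac12\int_{\R^d}|\Delta u|^2dx+\frac1{p+2}\int_{\R^d}|u|^{p+2}dx .
\]
The equation and the $\dot H^{s_c}$-norm are invariant under the scaling
\begin{equation}\label{scale}
u(t,x)\mapsto u^L(t,x):=L^{-\frac4p}u(L^{-4}t,L^{-1}x),\qquad L>0.
\end{equation}
The problem is mass-critical if $s_c=0$, energy-critical if $s_c=2$, and intercritical if $0<s_c<2$. In the last case no known conserved quantity controls the critical norm, and data in $\dot H^{s_c}$ have infinite energy in general.

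Fourth-order dispersion arises in models of laser propagation; see Karpman \cite{Kar} and Fibich, Ilan and Papanicolaou \cite{FIP}. The linear decay estimates are due to Ben-Artzi, Koch and Saut \cite{BKS}. Pausader \cite{P07} developed the theory in $H^2$. For scattering in $H^2$ in low dimensions we refer to Pausader and Xia \cite{PX}, and in the focusing case to Inui, Komada and Nishimura \cite{IKN}. Large data in the critical space were treated in \cite{P07,P09,MXZ} for $s_c=2$ and in \cite{PS} for $s_c=0$. For other values of $s_c$, Miao and Zheng \cite{MZ} proved scattering when $d\geq9$, $s_c\geq1$ and $f$ is smooth enough, \emph{assuming} that the solution stays bounded in $\dot H^{s_c}$. Without such an assumption, the known intercritical results require much more regularity than $s_c$. For instance, Miao, Wu and Zhang \cite{MWZ} treat the cubic equation in $H^s$ for $s>\frac{16}{11},\frac{16}9,\frac{45}{23}$ when $d=5,6,7$, where $s_c=\frac12,1,\frac32$. See Dinh \cite{Dinh} for other powers.

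The history of the second-order equation is parallel. Conditional results in the critical space go back to Kenig and Merle \cite{KM} and Killip and Visan \cite{KV}. The unconditional theory below the energy space began with Bourgain \cite{Bo98} and the $I$-method of Colliander, Keel, Staffilani, Takaoka and Tao \cite{I1,I2}. Dodson \cite{Do19} reached all $s>s_c$ for radial data and algebraic nonlinearities in dimensions two and three. The radial assumption was recently removed by Su and Zhao \cite{SZ} for the cubic equation on $\R^3$ and by Wang \cite{W} on $\R^2$. These works exclude $s=s_c$. Dodson \cite{Do20} obtained global solutions for data in a smaller scale-invariant space.

In this paper we remove the a priori bound, at the critical regularity itself, for every intercritical FNLS with algebraic nonlinearity in dimension $d\geq3$. Let
\[
S(t)=e^{it\Delta^2},\qquad X=L^{p+2}(\R^d),\qquad \delta=4-\frac{dp}{p+2},\qquad q=\frac{4p}\delta .
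\]
The norm of $L^q_tX$ is invariant under \eqref{scale} and serves as the scattering size.

\begin{definition}[solution]
A function $u:I\times\R^d\to\mathbb C$, with $0\in I$, is a solution to \eqref{eq} if $u\in C(I';\dot H^{s_c})\cap L^q(I';X)$ for all compact $I'\subset I$ and
\[
u(t)=S(t)u_0+i\int_0^tS(t-s)f(u(s))\,ds,\qquad t\in I.
\]
It has maximal lifespan if it has no extension to a larger interval, and it is global if $I=\R$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $d\geq3$, and let $p$ be an even integer with $0<s_c<2$.
\begin{enumerate}
\item For every $u_0\in\dot H^{s_c}(\R^d)$, the maximal-lifespan solution $u$ to \eqref{eq} is global.
\item If $u_0\in H^s(\R^d)$ for some $s\geq s_c$, then $u\in L^\infty(\R;H^s)\cap L^q(\R;X)$, and there exist $v_\pm\in H^s$ such that
\[
\|u(t)-S(t)v_\pm\|_{H^s}\longrightarrow0\qquad\text{as }t\to\pm\infty .
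\]
\end{enumerate}
\end{theorem}

\begin{remark}
$(i)$ The theorem covers $p=4,6,8,\dots$ when $d=3,4$; $p=2,4,6$ when $d=5$; and $p=2$ when $d=6,7$. In all these cases $s_c\geq\frac12$.

$(ii)$ Part $(2)$ with $s=s_c$ shows that for data of finite mass the bound $u\in L^\infty_t\dot H^{s_c}$ is automatic. We do not prove scattering for data of infinite mass.

$(iii)$ The proof uses that $f$ is a polynomial in $u$ and $\bar u$. It does not apply to other powers, and in particular not to the dimensions $d\geq9$ of \cite{MZ}. The condition $d\geq3$ provides $L^2_t$ Strichartz estimates.
\end{remark}

\subsection{The outline of the proof of Theorem \ref{main}}
Let $P_{\leq K}$ be a smooth projection to space frequencies $|\xi|\lesssim K$, and $\Pi_{\leq\Omega}$ a smooth projection to time frequencies $|\tau|\lesssim\Omega$; see Section \ref{notation}. Given a solution $u$ on $J=[0,T]$, let $U$ be the function that equals $u$ on $J$ and evolves by the free flow outside $J$. Put
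\begin{equation}\label{WB}
\Lambda=K^4,\qquad W=\Pi_{\leq\Lambda}U,\qquad B=\Pi_{>\Lambda}U=U-W .
\end{equation}

\begin{theorem}[Almost conservation for exponentially long times]\label{long}
Let $d,p$ be as in Theorem \ref{main}. For every sufficiently small $\eta>0$ there is $K_0$ with the following property. Suppose that $K\geq K_0$ and that $u_0\in H^2$ satisfies
\begin{equation}\label{hyp}
\mathcal E_K(u_0):=E(P_{\leq K}u_0)+K^4\|P_{>K}u_0\|_2^2+\|P_{>K}u_0\|_{\dot H^{s_c}}^2\leq\eta^4 .
\end{equation}
Then for every $0\leq T\leq\exp(K^3)$,
\begin{equation}\label{conc}
\sup_{t\in J}E(W(t))\leq\eta^2,\qquad \|B\|_{L^2(\R;X)}+\|B\|_{L^q(\R;X)}\leq\eta .
\end{equation}
\end{theorem}

Nothing here depends on the mass or on the full energy of $u_0$. To apply the theorem, we rescale so that a large frequency $N$ becomes $K$. The first two terms of $\mathcal E_K$ are then $O(c_N^2K^{4-2s_c})$, where $(c_N)$ is square summable over dyadic $N$. Hence $c_N^2\log N\to0$ along a subsequence, and we may take $K^3$ to be any fixed multiple of $\log N$. This controls the solution for times that are arbitrarily large powers of $N$, which gives global existence. For data of finite mass, an interaction Morawetz estimate shows that the solution has dispersed within such a time.

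To prove Theorem \ref{long}, we split $U$ into a persistent part, which is holomorphic in a strip around the real time axis, and radiation, whose $L^2_tX$-norm is bounded independently of $T$. The persistent part has size $e^{-c\Omega}$ at time frequency $\Omega$. The corresponding space frequency is only $\Omega^{1/4}$, and this is why we truncate in time: a gain $e^{-K}$ in place of $e^{-K^3}$ would restrict the argument to $s_c\geq\frac32$.

Several ingredients have precedents. The scheme is a form of the $I$-method \cite{I1}, and long-time $L^2_t$ bounds on high frequencies were combined with it by Dodson \cite{Do19}. An induction on frequency that turns a crude polynomial bound into a sharp one, as in Section \ref{induction}, is used in \cite{SZ}. That smoothness in time slows the exchange of energy between frequencies is a classical principle; compare \cite{Bo99} for linear equations. Interaction Morawetz estimates originate in \cite{I2}, and versions for FNLS with $d\geq5$ are in \cite{P09,MWZ}. Our passage from decay on average to scattering follows Tao \cite{Tao} and Dodson and Murphy \cite{DM}; see also \cite{W}.

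Section 2 contains the linear estimates and the local theory. In Section 3 we derive Theorem \ref{main} from Theorem \ref{long}, which is proved in Section 4. The Appendix contains an endpoint estimate needed only when $(d,p)=(3,4)$.

\subsection{Notations}\label{notation}
Implicit constants depend only on $d$, $p$, the cutoff $\chi$ below and, where it occurs, an arbitrarily large decay exponent $n$. We write $\langle t\rangle=(1+|t|^2)^{1/2}$ and $\langle g,h\rangle=\int g\bar h$. The space $L^aX$ is $L^a(\R;X)$, and $X'=L^{(p+2)'}$. We set
\[
r=p+2,\qquad q_0=\frac8{4-\delta},\qquad \kappa=8(p+1).
\]
Our assumptions give $0<\delta\leq2$, with $\delta=2$ only for $(d,p)=(3,4)$, and
\begin{equation}\label{exps}
2<q_0\leq4\leq r<q,\qquad \frac1{q_0'}=\frac1{q_0}+\frac pq=\frac12+\frac\delta8,\qquad \dot H^{2-\frac\delta2}\subset X .
\end{equation}

Fix an even smooth function $0\leq\chi\leq1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For real $M,\Omega>0$ let
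\[
P_{\leq M}=\chi(\Delta^2/M^4),\qquad P_M=P_{\leq M}-P_{\leq M/2},\qquad \Pi_{\leq\Omega}=\chi(-i\partial_t/\Omega),
\]
and $P_{>M}=1-P_{\leq M}$, $\Pi_{>\Omega}=1-\Pi_{\leq\Omega}$. Thus $\Pi_{\leq\Omega}$ is convolution in time with $\psi_\Omega(t)=\Omega\psi(\Omega t)$, where $\psi$ is an entire function that decays rapidly in every horizontal strip. Note that $\Pi_{\leq M^4}S(t)g=P_{\leq M}S(t)g$. The \emph{spectrum} of a function is the support of its Fourier transform in $t$. Finally,
\[
GH(t)=\int_{-\infty}^tS(t-s)H(s)\,ds,\qquad \Gamma_\Omega=\Pi_{>\Omega}G .
\]

\section{Preliminaries}

\subsection{Strichartz estimates and local theory}
By \cite{BKS}, $\|S(t)\|_{L^1\to L^\infty}\lesssim|t|^{-d/4}$. The Hessian of $|\xi|^4$ is nondegenerate for $\xi\neq0$, so stationary phase and interpolation also give
\begin{equation}\label{disp}
\|S(t)P_M\|_{L^{b'}\to L^b}\lesssim\big(M\langle M^4t\rangle^{-\frac12}\big)^{d(1-\frac2b)},\qquad 2\leq b\leq\infty .
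\end{equation}
In particular $\|S(t)\|_{X'\to X}\lesssim|t|^{-1+\delta/4}$, and
\begin{equation}\label{kbound}
\|S(t)P_{>M}\|_{X'\to X}\lesssim M^{4-\delta}k(M^4t),\qquad k(t):=\min\big\{|t|^{-1+\frac\delta4},|t|^{-2+\frac\delta2}\big\}.
\end{equation}
By Keel and Tao \cite{KT}, $L^2$-boundedness and $L^1\to L^\infty$ decay of order $|t|^{-\sigma}$ imply the homogeneous and retarded Strichartz estimates in $L^a_tL^b_x$ whenever $\frac1a+\frac\sigma b=\frac\sigma2$, $a\geq2$ and $b<\infty$. We apply this with $\sigma=\frac d4$ to $S(t)$, and with $\sigma=\frac d2$ at unit frequency. Since $r\geq\frac{2d}{d-2}$, Sobolev embedding, Bernstein's inequality and scaling give
\begin{gather}
\|S(t)g\|_{L^{q_0}X}\lesssim\|g\|_2,\qquad \|GH\|_{L^{q_0}X\cap L^\infty L^2}\lesssim\|H\|_{L^{q_0'}X'},\label{str1}\\
\|S(t)g\|_{L^qX}\lesssim\|g\|_{\dot H^{s_c}},\label{str2}\\
\|S(t)P_Mg\|_{L^2X}\lesssim M^{-\frac\delta2}\|g\|_2,\qquad \|GP_MH\|_{L^2X}\lesssim M^{-\delta}\|H\|_{L^2X'} .\label{str3}
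\end{gather}

\begin{proposition}[Local theory]\label{local}
Every $u_0\in\dot H^{s_c}$ generates a unique maximal-lifespan solution $u$ on an open interval $I$, and the following hold.
\begin{enumerate}
\item If $\sup I<\infty$, then $\|u\|_{L^q([0,\sup I);X)}=\infty$.
\item If $u_0^j\to u_0$ in $\dot H^{s_c}$, the corresponding solutions converge to $u$ in $L^q(I';X)$ for every compact $I'\subset I$.
\item There is $\eta_*>0$ such that $\|S(t-t_0)u(t_0)\|_{L^q([t_0,\infty);X)}\leq\eta_*$ implies $\|u\|_{L^q([t_0,\infty);X)}\leq2\eta_*$.
\item If $\|u\|_{L^q([0,\infty);X)}<\infty$ and $u_0\in\dot H^s$ with $s\geq0$, then $u$ is bounded in $\dot H^s$ for $t\geq0$, and $S(-t)u(t)$ converges in $\dot H^s$ as $t\to\infty$.
\item If $u_0\in H^2$, then $u\in C(\R;H^2)$, and mass and energy are conserved.
\end{enumerate}
\end{proposition}

\begin{proof}
This is the standard argument of \cite{CW}. The Hardy--Littlewood--Sobolev inequality shows that $G$ maps $L^{q/(p+1)}X'$ to $L^qX$. With \eqref{str2} and
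\begin{equation}\label{lip}
\|f(u)-f(v)\|_{X'}\lesssim(\|u\|_X^p+\|v\|_X^p)\|u-v\|_X,
\end{equation}
this gives a contraction in $L^qX$ on any interval where the free evolution is small. Regularity persists by \eqref{str1} and the fractional product rule
\[
\big\||\nabla|^sf(u)\big\|_{L^{q_0'}X'}\lesssim\|u\|_{L^qX}^p\big\||\nabla|^su\big\|_{L^{q_0}X},\qquad s\geq0 .
\]
Subdividing time yields (1)--(4). For (5), see \cite{P07}.
\end{proof}

\subsection{Projections in time frequency}

\begin{lemma}\label{kernel}
Let $M=\Omega^{1/4}$. Then
\begin{equation}\label{split}
\Pi_{\leq\Omega}G=GP_{\leq M}+\cM_\Omega,\qquad \Gamma_\Omega=GP_{>M}-\cM_\Omega,
\end{equation}
where $\cM_\Omega$ is convolution in time with Fourier multipliers $m_\Omega(t)$ that satisfy, for $0\leq s\leq2$ and $M'>0$,
\begin{align}
\|m_\Omega(t)\|_{X'\to\dot H^s}&\lesssim M^{s+2-\frac\delta2}\langle\Omega t\rangle^{-n},\label{m1}\\
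\|P_{>M'}m_\Omega(t)\|_{X'\to X}&\lesssim (M')^{-\delta}\,\Omega\langle\Omega t\rangle^{-n}.\label{m2}
\end{align}
\end{lemma}

\begin{proof}
The kernel of $\Pi_{\leq\Omega}G$ has symbol $\int_0^\infty\psi_\Omega(t-s)e^{is|\xi|^4}ds$. For $t<0$ we call this $m_\Omega(t,\xi)$. For $t>0$ it equals $\chi(|\xi|^4/\Omega)e^{it|\xi|^4}+m_\Omega(t,\xi)$, with
\[
m_\Omega(t,\xi)=-\int_{-\infty}^0\psi_\Omega(t-s)e^{is|\xi|^4}ds .
\]
In both cases $|t-s|\geq|t|$ on the domain of integration. Estimating directly, or after one integration by parts, we get $|m_\Omega(t,\xi)|\lesssim\langle\Omega t\rangle^{-n}\Omega/(\Omega+|\xi|^4)$. Now use $X'\subset\dot H^{-2+\delta/2}$ and $\dot H^{2-\delta/2}\subset X$.
\end{proof}

We measure radiation at time frequencies above $\Omega$ in the norm
\[
\|v\|_{Y_\Omega}=\Omega^{\frac\delta8}\|v\|_{L^2X}+\|v\|_{L^{q_0}X}.
\]

\begin{lemma}\label{gamma}
Uniformly in $\Omega>0$, we have $\|\Pi_{>\Omega}S(t)g\|_{Y_\Omega}\lesssim\|P_{>\Omega^{1/4}}g\|_2$, and
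\begin{align}
\|\Gamma_\Omega(H_1+H_2)\|_{Y_\Omega}&\lesssim\Omega^{-\frac\delta8}\|H_1\|_{L^2X'}+\|H_2\|_{L^{q_0'}X'},\label{g1}\\
\|\Gamma_\Omega(H_1+H_2)\|_{L^qX}&\lesssim\Omega^{\frac1q-\frac\delta4}\|H_1\|_{L^{q/2}X'}+\|H_2\|_{L^{q/(p+1)}X'} .\label{g2}
\end{align}
\end{lemma}

\begin{proof}
By scaling, take $\Omega=1$. The homogeneous estimate follows from \eqref{str1} and \eqref{str3}. The bound $\Gamma_1:L^2X'\to L^2X$ follows from \eqref{split}, \eqref{m1} and \eqref{str3}, summed over dyadic $M>1$. The kernel of $\Gamma_1$ has $X'\to X$ norm $O(k(t))$, and $k\in L^m$ for $1<m<\frac4{4-\delta}$. The other bounds thus follow from Young's inequality, with $\frac1m=1-\frac\delta8$ or $\frac1m=1-\frac1q$, and from the Hardy--Littlewood--Sobolev inequality.
\end{proof}

We also need to treat sources that do not decay in time. Define
\[
(\cX,\cY)=\begin{cases}(X,X'),&\delta<2,\\ (L^6\cap L^{5,\infty},\ L^{\frac65}\cap L^{\frac{15}{13},\infty}),&\delta=2.\end{cases}
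\]
In both cases $L^2\cap X\subset\cX\subset X$, and H\"older's inequality gives
\begin{equation}\label{holder}
\|g_1\cdots g_ph\|_{\cY}\lesssim\|g_1\|_X\cdots\|g_p\|_X\|h\|_{\cX}.
\end{equation}

\begin{lemma}\label{bounded}
For $H\in L^\infty\cY\cap L^1X'$ we have $\|\Gamma_1H\|_{L^\infty\cX}\lesssim\|H\|_{L^\infty\cY}$.
\end{lemma}

For $\delta<2$ this holds because $k\in L^1$. The case $\delta=2$ is proved in the Appendix.

Finally, let $u$ be an $H^2$ solution, and let $J,U,W,B$ be as in \eqref{WB}. With $F=\one_Jf(U)$ we have $U=S(t)u_0+iGF$. Hence, for $M=\Omega^{1/4}$,
\begin{equation}\label{normal}
\Pi_{>\Omega}U=S(t)P_{>M}u_0+i\Gamma_\Omega F,\qquad W=P_{\leq K}U+i\cM_\Lambda F .
\end{equation}

\section{Global existence and scattering}

In this section we assume Theorem \ref{long}, with a fixed small $\eta$, and prove Theorem \ref{main}. By the symmetry $u(t)\mapsto\bar u(-t)$ it is enough to consider $t\geq0$. Note that \eqref{conc} implies
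\begin{equation}\label{uB}
\|u(t)\|_X\lesssim1+\|B(t)\|_X\quad(t\in J),\qquad \|B\|_{L^aX}\leq\eta\quad(2\leq a\leq q).
\end{equation}

\subsection{Global existence}

\begin{lemma}[Choice of scale]\label{choice}
Let $u_0\in\dot H^{s_c}$. There is a sequence of dyadic numbers $N\to\infty$ along which, for every fixed $\gamma>0$,
\[
\mathcal E_K(u_0^L)\longrightarrow0,\qquad\text{where}\quad K=(\gamma\log N)^{\frac13},\quad L=N/K .
\]
\end{lemma}

\begin{proof}
Put $c_N^2=N^{2s_c-4}\int\min\{|\xi|,N\}^4|\hat u_0(\xi)|^2d\xi$. Since $0<s_c<2$, we have $\sum_{N\in2^{\mathbb Z}}c_N^2\lesssim\|u_0\|_{\dot H^{s_c}}^2$. As the harmonic series diverges, $c_N^2\log N\to0$ along some sequence $N\to\infty$. Sobolev embedding and interpolation give $\|g\|_X^r\lesssim\|g\|_{\dot H^{s_c}}^p\|\Delta g\|_2^2$. Therefore
\[
E(P_{\leq N}u_0)+N^4\|P_{>N}u_0\|_2^2\leq C(u_0)c_N^2N^{4-2s_c}.
\]
The scaling \eqref{scale} sends frequency $N$ to $K$ and multiplies the energy by $L^{2s_c-4}$. Thus
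\[
\mathcal E_K(u_0^L)\leq C(u_0)c_N^2K^{4-2s_c}+\|P_{>N}u_0\|_{\dot H^{s_c}}^2 .
\]
Since $s_c\geq\frac12$, we have $K^{4-2s_c}\leq K^3=\gamma\log N$ for large $N$.
\end{proof}

\noindent{\bf The proof of Theorem \ref{main} (1):} Take $\gamma=5$ and a large $N$ from Lemma \ref{choice}. Choose $u_0^j\in H^2$ converging to $u_0$ in $\dot H^{s_c}$. The functional $\mathcal E_K$ is continuous on $\dot H^{s_c}$, so $(u_0^j)^L$ satisfies \eqref{hyp} for large $j$. By \eqref{uB}, the rescaled solutions are bounded in $L^q([0,N^5];X)$ uniformly in $j$. Since $N^5L^{-4}\geq N$, the solutions $u^j$ are uniformly bounded in $L^q([0,N];X)$. By Proposition \ref{local} (1) and (2), $u$ exists on $[0,N]$. Letting $N\to\infty$ completes the proof.\qed

\subsection{An interaction Morawetz estimate}
For FNLS, the relative velocity of two wave packets need not be parallel to their relative momentum. We therefore use a vector field whose derivative is close to a multiple of the identity. Polynomial losses will be harmless.

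\begin{lemma}\label{morawetz}
There exist $\alpha\in(0,1)$ and $C_1$, depending only on $d,p$, such that the following holds. Let $M\geq1$, and let $V\in C^1([0,T];L^2)$ have Fourier support in $\{|\xi|\leq2M\}$ and satisfy $\|V(t)\|_2\leq M$. Put $e=iV_t+\Delta^2V+f(V)$. Then for all $R\geq1$,
\[
\frac1T\int_0^T\|V\|_\infty^{p+4}dt\lesssim M^{C_1}\Big(R^{-\alpha}+\frac{R^2}T+\frac{R^2}T\int_0^T\|e\|_{X'}dt\Big).
\]
\end{lemma}

\begin{proof}
For $z\in\R^d$ define
\[
g(z)=\langle z/R\rangle^{-\frac\alpha2}\chi(|z|/R^2),\qquad \mathbf b(z)=g(z)^2z,\qquad \mathbf n(z)=\frac z{(R^2+|z|^2)^{1/2}} .
\]
Then $|\mathbf b|\lesssim R^2$, $|\mathbf n|\leq1$, and
\begin{equation}\label{db}
\partial_j\mathbf b_k=g^2(\delta_{jk}-\alpha\mathbf n_j\mathbf n_k)+O(R^{-\alpha}),
\end{equation}
where the error comes from differentiating the cutoff. All derivatives of $g$ and $\mathbf n$, and all derivatives of $\mathbf b$ of order at least two, are $O(R^{-1})$. Below, these functions are evaluated at $z=x-y$.

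The function $\Phi(t,x,y)=V(t,x)V(t,y)$ solves
\[
\Phi_t=i(\mathcal H+\mathcal P)\Phi-i\big(e(x)V(y)+V(x)e(y)\big),
\]
where $\mathcal H=\Delta_x^2+\Delta_y^2$ and $\mathcal P=|V(x)|^p+|V(y)|^p$. Let $D^-=-i(\nabla_x-\nabla_y)$, let $\mathcal A=\frac12(\mathbf b\cdot D^-+D^-\cdot\mathbf b)$, and set $\mathcal I(t)=\langle\mathcal A\Phi,\Phi\rangle$. Both $V$ and $e$ have Fourier support in $\{|\xi|\lesssim M\}$. By Bernstein's inequality, $|\mathcal I|\lesssim R^2M^C$ and
\begin{equation}\label{dI}
-\mathcal I'=\langle i[\mathcal H,\mathcal A]\Phi,\Phi\rangle+\langle i[\mathcal P,\mathcal A]\Phi,\Phi\rangle+O(R^2M^C\|e\|_{X'}).
\end{equation}

We have $i[\mathcal P,\mathcal A]=-\mathbf b\cdot(\nabla_x-\nabla_y)\mathcal P$. Integrating by parts and using \eqref{db}, we find
\begin{align}
\langle i[\mathcal P,\mathcal A]\Phi,\Phi\rangle&=\frac{2p}r\iint(\operatorname{div}\mathbf b)(x-y)|V(x)|^r|V(y)|^2dxdy\notag\\
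&\geq c\iint_{|x-y|\leq R}|V(x)|^r|V(y)|^2dxdy-CR^{-\alpha}M^C .\label{pot}
\end{align}
By Bernstein's inequality, $|V|\geq\frac12\|V\|_\infty$ on some ball of radius $c/M$. So the last integral is at least $cM^{-2d}\|V\|_\infty^{p+4}$.

For the kinetic term, let $(\xi,\xi')$ be dual to $(x,y)$, and put
\[
w=|\xi|^2\xi-|\xi'|^2\xi'=Q(\xi-\xi'),\qquad Q=\tfrac12(|\xi|^2+|\xi'|^2)\mathrm{Id}+\tfrac12(\xi+\xi')\otimes(\xi+\xi').
\]
Then $i[\mathcal H,\mathcal A]=4\sum_{j,k}(\partial_j\mathbf b_k)w_j(D)D_k^-$, up to an operator of order at most three with coefficients $O(R^{-1})$. Let $\Psi=g\Phi$. Using \eqref{db} and commuting $g$ with derivatives, we obtain
\[
\langle i[\mathcal H,\mathcal A]\Phi,\Phi\rangle=4\re\sum_{j,k}\big\langle(\delta_{jk}-\alpha\mathbf n_j\mathbf n_k)w_j(D)\Psi,D_k^-\Psi\big\rangle+O(R^{-\alpha}M^C).
\]
By Plancherel, the terms with $\delta_{jk}$ contribute at least $2\|\nabla_{x,y}D^-\Psi\|_2^2$. In the terms with $\alpha$, write $w(D)=Q(D)D^-$ and integrate by parts once. They are bounded by $C\alpha\|\nabla_{x,y}D^-\Psi\|_2^2+CR^{-1}M^C$. For small $\alpha$ we conclude that $\langle i[\mathcal H,\mathcal A]\Phi,\Phi\rangle\geq-CR^{-\alpha}M^C$. Insert this and \eqref{pot} into \eqref{dI}, and integrate over $[0,T]$.
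\end{proof}

\subsection{Decay on average}

\begin{lemma}\label{decay}
For every $n$ there is $\gamma\geq5$ such that the following holds for all large $N$. Let $K=(\gamma\log N)^{1/3}$ and $T=N^\gamma$. If $u_0\in H^2$ satisfies \eqref{hyp} and $\|u_0\|_2\leq N^2$, then
\[
\frac1T\int_0^T\|u(t)\|_{p+1}^{p+1}dt\leq N^{-n}.
\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{long} on $J=[0,T]$, and set $\beta(M)=\frac1T\int_J\|P_{>M}u\|_Xdt$. By \eqref{uB}, $\beta(M)\lesssim1$. By \eqref{lip} and \eqref{uB},
\begin{equation}\label{avg}
\frac1T\int_J\|f(u)-f(P_{\leq M}u)\|_{X'}dt\lesssim\beta(M)+T^{-1}.
\end{equation}
For $M\geq2K$, \eqref{normal} gives $P_{>M}u=P_{>M}B+iP_{>M}\cM_\Lambda P_{>M/2}F$ on $J$. Since $f$ is a polynomial of degree $p+1$, we have $P_{>M/2}f(P_{\leq M/\kappa}u)=0$. Hence \eqref{m2} and \eqref{avg} imply
\[
\beta(M)\leq CT^{-\frac12}+CK^{-\delta}\beta(M/\kappa),\qquad M\geq2K .
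\]
Let $n_1$ be large and take $\gamma=6n_1$. Starting from $M=N^2$ or $M=N^2/\kappa$, we can iterate this inequality at least $\log N/\log\kappa$ times. Since $K\to\infty$ with $N$, we get $\beta(N^2)+\beta(N^2/\kappa)\lesssim N^{-3n_1}$ for large $N$.

Now let $M=N^2$ and $V=P_{\leq M}u$. The error in Lemma \ref{morawetz} is
\[
e=f(V)-f(u)+P_{>M}\big(f(u)-f(P_{\leq M/\kappa}u)\big).
\]
By \eqref{avg}, the mean of $\|e\|_{X'}$ over $J$ is $O(N^{-3n_1})$. With $R=N^{n_1}$, Lemma \ref{morawetz} bounds the mean of $\|V\|_\infty^{p+4}$ by $CN^{2C_1-\alpha n_1}$. Interpolating with $\|V\|_2\leq N^2$ and adding $\beta(M)$, we get
\[
\frac1T\int_J\|u\|_Xdt\lesssim N^{C-cn_1},
\]
where $c,C>0$ depend only on $d,p$. Finally, H\"older's inequality and \eqref{uB} give
\[
\|u\|_{p+1}^{p+1}\leq\|u\|_2^{\frac2p}\|u\|_X^{p+1-\frac2p}\lesssim N^2\big(\|u\|_X+\|B\|_X^{p+1}\big).
\]
The lemma follows on taking $n_1$ large.
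\end{proof}

\subsection{Scattering}

\noindent{\bf The proof of Theorem \ref{main} (2):} By Proposition \ref{local} (4), it suffices to show that $u\in L^q([0,\infty);X)$ when $u_0\in H^{s_c}$. Let $n$ be a large constant depending on $d,p$, and let $\gamma$ be given by Lemma \ref{decay}. Take $N,K,L$ from Lemma \ref{choice} with $N$ large, and put $T=N^\gamma$. We have $\|u_0^L\|_2=L^{s_c}\|u_0\|_2\leq N^2$. Also $TL^{-4}\geq N$, so \eqref{str2} gives $\|S(t)u_0^L\|_{L^q([T/2,\infty);X)}\leq\eta/2$.

Consider the approximations $(P_{\leq j}u_0)^L\in H^2$ with $j$ large. Renaming such an approximation $u_0$, we have \eqref{hyp} and
\begin{equation}\label{tail}
\|u_0\|_2\leq N^2,\qquad \|S(t)u_0\|_{L^q([T/2,\infty);X)}\leq\eta .
\end{equation}
We claim that for some $t_0\in[T/2,T]$,
\begin{equation}\label{claim}
\|S(t-t_0)u(t_0)\|_{L^q([t_0,\infty);X)}\lesssim\eta .
\end{equation}
Since $\eta$ is small, \eqref{claim}, Proposition \ref{local} (3) and \eqref{uB} bound the $L^q([0,\infty);X)$-norm uniformly in $j$. The result then follows from Proposition \ref{local} (2).

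By Lemma \ref{decay} and Fubini's theorem, we can choose $t_0\in[T/2,T]$ with
\begin{equation}\label{t0}
\int_0^{t_0}\langle t_0-s\rangle^{-\frac32}\|u(s)\|_{p+1}^{p+1}ds\lesssim N^{-n}.
\end{equation}
Apply Theorem \ref{long} with $J=[0,t_0]$, so that $U(t)=S(t-t_0)u(t_0)$ for $t\geq t_0$. Choose $\nu\in2^{-\mathbb N}K$ with $\nu\sim N^{-6}$. We split $U$ into three frequency ranges and take all norms over $t\geq t_0$.

{\bf Low frequencies.} By \eqref{str2} and mass conservation, $\|P_{\leq\nu}U\|_{L^qX}\lesssim\nu^{s_c}N^2\lesssim N^{-1}$.

{\bf High frequencies.} By \eqref{normal}, $P_{>K}U=B+i\cM_\Lambda F$. By \eqref{uB} we can write $F=F_1+F_2$ with $\|F_1\|_{X'}\lesssim\one_J$ and $\|F_2\|_{L^{q/(p+1)}X'}\lesssim\eta^{p+1}$. For $t\geq t_0$, \eqref{m1} gives $\|\cM_\Lambda F_1(t)\|_X\lesssim K^{-\delta}\langle\Lambda(t-t_0)\rangle^{-2}$. By \eqref{m1} and Young's inequality, $\|\cM_\Lambda F_2\|_{L^qX}\lesssim\eta^{p+1}$. Hence $\|P_{>K}U\|_{L^qX}\lesssim\eta+K^{-\delta}$.

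{\bf Medium frequencies.} Let $P=P_{\leq K}-P_{\leq\nu}$. The term $PS(t)u_0$ is controlled by \eqref{tail}. It remains to estimate
\[
\mathcal D(t)=iP\int_0^{t_0}S(t-s)f(u(s))\,ds .
\]
This is a free solution with $L^2$-norm $O(N^2)$, so $\|\mathcal D\|_{L^{q_0}X}\lesssim N^2$. Since $d\geq3$, \eqref{disp} gives $\|S(t)P\|_{L^1\to L^\infty}\lesssim N^C\langle t\rangle^{-3/2}$. Thus $\|\mathcal D\|_{L^\infty_{t,x}}\lesssim N^{C-n}$ by \eqref{t0}. Interpolating first in $x$ and then in $t$, we obtain $\|\mathcal D\|_{L^qX}\lesssim N^{C-cn}\leq N^{-1}$ if $n$ is large.

This proves \eqref{claim} for large $N$, and hence Theorem \ref{main}.\qed

\section{The almost conservation law}

We now prove Theorem \ref{long}. With $U,W,B$ depending on $T$ as in \eqref{WB}, let
\[
\mathcal N(T)=\sup_{t\in J}E(W(t))^{\frac12}+\|B\|_{L^qX}+K^2\|B\|_{Y_\Lambda}.
\]
Since $f(u)\in C(\R;X')$, it follows from \eqref{normal} and Lemmas \ref{kernel} and \ref{gamma} that $\mathcal N$ is finite and continuous. At $T=0$ we have $F=0$, so $\mathcal N(0)\lesssim\eta^2$ by \eqref{hyp}. By continuity, it suffices to prove the following.

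\begin{proposition}\label{boot}
Assume \eqref{hyp}, with $\eta$ small and $K\geq K_0(\eta)$. If $T\leq\exp(K^3)$ and $\mathcal N(T)\leq\eta$, then $\mathcal N(T)\lesssim\eta^2$.
\end{proposition}

We assume these hypotheses for the rest of the section. Implicit constants do not depend on $\eta,K,T$. Since $K_0$ is chosen after $\eta$, each negative power of $K$ that occurs below may be taken smaller than any given power of $\eta$. We put
\[
\lambda=\eta^{\frac2r},\qquad \rho(t)=1+\dist(t,J),\qquad A_\Omega=\Pi_{\leq\Omega}U .
\]
Thus $\lambda^{p+1}\leq\eta\leq\lambda$, and $\|U\|_X\lesssim\lambda+\|B\|_X$ on $J$. By \eqref{exps}, for any $v$,
\begin{equation}\label{rough}
\big\|\,\|B\|_X^p\|v\|_X\big\|_{L^{q_0'}_t}\leq\eta^p\|v\|_{L^{q_0}X}.
\end{equation}
We shall often use that $\int\langle t-s\rangle^{-n}\rho(s)^mds\lesssim\rho(t)^m$ when $n>m+1$.

\subsection{Bounds on the low time frequencies}

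\begin{lemma}\label{low}
We have $E(W(0))\lesssim\eta^4$. Moreover, if $1\leq\Omega\leq\Lambda/2$ or $\Omega=\Lambda$, and $M=\Omega^{1/4}$, then for all $t\in\R$
\[
\|A_\Omega(t)\|_X\lesssim\lambda\rho(t),\qquad \|\partial_tA_\Omega(t)\|_2\lesssim\eta M^2,\qquad \|\partial_tA_\Omega(t)\|_X\lesssim\eta M^{4-\frac\delta2}.
\]
\end{lemma}

\begin{proof}
We have $\|F\|_{X'}\lesssim\lambda^{p+1}+\|B\|_X^{p+1}$. By \eqref{rough}, the last term is $O(\eta^{p+1}K^{-2})$ in $L^{q_0'}_t$. Since $\Omega^{1/q_0'}=M^{2+\delta/2}$ and $M\leq K$, H\"older's inequality gives
\begin{equation}\label{Favg}
\Omega\int\langle\Omega(t-s)\rangle^{-2}\|F(s)\|_{X'}ds\lesssim\lambda^{p+1}+\eta^{p+1}M^{\frac\delta2}.
\end{equation}
For $\Omega=\Lambda$ the second term dominates. By \eqref{normal} and \eqref{m1},
\[
\sup_{t\in\R}\|W(t)-P_{\leq K}U(t)\|_{\dot H^2\cap X}\lesssim\eta^{p+1}.
\]
At $t=0$ this proves the first assertion. On $J$ it gives $\|\Delta P_{\leq K}U\|_2\lesssim\eta$ and $\|P_{\leq K}U\|_X\lesssim\lambda$. Outside $J$, $P_{\leq K}U$ is a free solution, and
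\[
\|(S(t)-1)g\|_X\lesssim\|(S(t)-1)g\|_{\dot H^{2-\delta/2}}\lesssim|t|^{\frac\delta8}\|\Delta g\|_2 .
\]
Hence $\|\Delta W\|_2\lesssim\eta$ and $\|W\|_X\lesssim\lambda\rho$ on all of $\R$. The same bounds hold for $A_\Omega=\Pi_{\leq\Omega}W$ when $\Omega\leq\Lambda/2$.

Bernstein's inequality in time gives $\|\Delta\partial_tA_\Omega\|_2\lesssim\eta M^4$, so $\|P_{>M}\partial_tA_\Omega\|_2\lesssim\eta M^2$. For the low space frequencies we use the equation $\partial_tA_\Omega=i\Delta^2A_\Omega+i\Pi_{\leq\Omega}F$ and \eqref{Favg}:
\[
\|P_{\leq M}\partial_tA_\Omega\|_2\lesssim\eta M^2+M^{2-\frac\delta2}\big(\lambda^{p+1}+\eta^{p+1}M^{\frac\delta2}\big)\lesssim\eta M^2 .
\]
The bound in $X$ follows by interpolation and \eqref{exps}.
\end{proof}

\subsection{Analyticity in time up to radiation}
Write $\sigma(\Omega)=\|\Pi_{>\Omega}U\|_{Y_\Omega}$. The next lemma is the only place where the restriction on $T$ is used.

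\begin{lemma}\label{analytic}
For $K^3\leq\Omega\leq\Lambda$ we have $\sigma(\Omega)\lesssim K$.
\end{lemma}

\begin{proof}
Let $\Sigma=\{\zeta\in\mathbb C:|\im\zeta|<2\}$, and write $\rho(\zeta)=\rho(\re\zeta)$. Put
\[
\ell=A_1,\qquad \theta=\Pi_{\leq1/4}\one_J .
\]
Both extend holomorphically to $\Sigma$; for $\ell$ we use $\ell=\psi_2*\ell$. By Lemma \ref{low}, on $\Sigma$,
\begin{equation}\label{ell}
\|\ell\|_X\lesssim\lambda\rho,\qquad \|\partial_\zeta\ell\|_{L^2\cap X}\lesssim\eta,\qquad |\theta|\lesssim\rho^{-n}.
\end{equation}
On $\R$ we also have $|\one_J-\theta|\lesssim\langle\dist(t,\partial J)\rangle^{-n}$. For holomorphic $g:\Sigma\to X$ we define
\[
f(g)=g^{\frac p2+1}(g^*)^{\frac p2},\qquad g^*(\zeta)=\overline{g(\bar\zeta)} .
\]
This is holomorphic with values in $X'$, and agrees with $|g|^pg$ on $\R$. Convolution operators in time act along horizontal lines and preserve holomorphy.

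{\bf Step 1: The analytic part.} Let $\mathcal O$ be the Banach space of holomorphic functions $h:\Sigma\to X$ with $\|h\|_{\mathcal O}=\sup_\Sigma\|h\|_{\cX}<\infty$. We solve
\begin{equation}\label{fix}
h=\mathcal T(h):=i\Gamma_1\big(\theta f(\ell+h)\big)
\end{equation}
in the ball $\|h\|_{\mathcal O}\leq\lambda$. The integral defining $\mathcal T(h)$ converges absolutely in $X$ because $\theta$ decays rapidly. By \eqref{holder}, \eqref{ell} and Lemma \ref{bounded}, on this ball
\[
\|\mathcal T(h)-\mathcal T(\tilde h)\|_{\mathcal O}\lesssim\lambda^p\|h-\tilde h\|_{\mathcal O}.
\]
On each horizontal line, $\theta\,\Pi_{\leq1/4}f(\ell)$ has spectrum in $[-1,1]$, so $\Gamma_1$ annihilates it. Moreover,
\[
\Pi_{>1/4}f(\ell)(\zeta)=\int\psi_{1/4}(s)\big(f(\ell)(\zeta)-f(\ell)(\zeta-s)\big)ds
\]
has $\cY$-norm $O(\eta\lambda^p\rho^p)$, by \eqref{holder} and \eqref{ell}. Hence $\|\mathcal T(0)\|_{\mathcal O}\lesssim\eta\lambda^p$. For small $\eta$ the contraction principle gives a solution $h$ of \eqref{fix}. We set $a=\ell+h$, so that $\|a\|_X\lesssim\lambda\rho$ on $\Sigma$.

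{\bf Step 2: The radiation.} On $\R$, let $b=U-a=\Pi_{>1}U-h$. Subtracting \eqref{fix} from \eqref{normal}, we get
\[
b=S(t)P_{>1}u_0+i\Gamma_1\big(\one_J(f(U)-f(a))\big)+i\Gamma_1\big((\one_J-\theta)f(a)\big).
\]
The last source is $O(1)$ in $L^2X'$, uniformly in $T$. On $J$, \eqref{lip} gives
\[
\|f(U)-f(a)\|_{X'}\lesssim(\lambda^p+\|B\|_X^p)\|b\|_X .
\]
By \eqref{hyp}, Lemma \ref{gamma} and \eqref{rough},
\[
\|b\|_{Y_1}\lesssim1+(\lambda^p+\eta^p)\|\one_Jb\|_{Y_1}.
\]
The last norm is finite, since $b$ is bounded in $X$ on the compact interval $J$. Therefore $\|b\|_{Y_1}\lesssim1$.

{\bf Step 3: Exponential decay.} The function $H=\theta f(a)$ is holomorphic in $\Sigma$ and decays rapidly there, and $\|H(\cdot\pm i)\|_{L^2X'}\lesssim(1+T)^{1/2}$. Shifting the contour, we can write $\Pi_{>\Omega/2}H=\sum_\pm k_\pm*H(\cdot\mp i)$, where the scalar kernels $k_\pm$ have symbols
\[
\big(1-\chi(2\tau/\Omega)\big)\one_{\pm\tau>0}\,e^{-|\tau|}.
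\]
These symbols are $O(e^{-\Omega/2})$ in $H^1(\R)$, so $\|k_\pm\|_{L^1}\lesssim e^{-\Omega/2}$. For $\Omega\geq2$ we have $\Pi_{>\Omega}\ell=0$ and $\Pi_{>\Omega}h=i\Gamma_\Omega\Pi_{>\Omega/2}H$. By \eqref{g1},
\[
\sigma(\Omega)\lesssim\Omega^{\frac\delta8}\|b\|_{Y_1}+e^{-\Omega/2}(1+T)^{\frac12}.
\]
This is $O(K)$ when $K^3\leq\Omega\leq K^4$ and $T\leq\exp(K^3)$.
\end{proof}

\subsection{Induction on the time frequency}\label{induction}

\begin{lemma}\label{high}
We have $K^2\|B\|_{Y_\Lambda}+\|B\|_{L^qX}\lesssim\eta^2$. Moreover, $Z:=\Pi_{>\Lambda/\kappa}U$ satisfies
\begin{equation}\label{Z}
\|Z\|_{L^2X}\lesssim\eta K^{-2-\frac\delta2},\qquad \|Z\|_{L^{q_0}X}\lesssim\eta K^{-2},\qquad \|Z\|_{L^qX}\lesssim\eta .
\end{equation}
\end{lemma}

\begin{proof}
Let $K^3\leq\Omega\leq\Lambda$ and $A=A_{\Omega/\kappa}$. The spectrum of $f(A)$ lies in $[-\Omega/4,\Omega/4]$. Hence
\[
H_\Omega(t):=\Pi_{>\Omega/2}\big(\one_Jf(A)\big)(t)=\int\psi_{\Omega/2}(t-s)\big(\one_J(t)-\one_J(s)\big)f(A(s))\,ds .
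\]
The integrand vanishes unless a point of $\partial J$ lies between $t$ and $s$. By Lemma \ref{low}, $\|H_\Omega(t)\|_{X'}\lesssim\langle\Omega\dist(t,\partial J)\rangle^{-2}$. Since $\Gamma_\Omega=\Gamma_\Omega\Pi_{>\Omega/2}$, \eqref{normal} becomes
\begin{equation}\label{rec}
\Pi_{>\Omega}U=S(t)P_{>\Omega^{1/4}}u_0+i\Gamma_\Omega H_\Omega+i\Gamma_\Omega\big(\one_J(f(U)-f(A))\big).
\end{equation}
By \eqref{hyp}, $\|P_{>\Omega^{1/4}}u_0\|_2\lesssim\eta^2\Omega^{-1/2}$. On $J$ we have
\[
\|f(U)-f(A)\|_{X'}\lesssim(1+\|B\|_X^p)\|\Pi_{>\Omega/\kappa}U\|_X .
\]
Lemma \ref{gamma} and \eqref{rough} now give
\[
\sigma(\Omega)\lesssim\eta^2\Omega^{-\frac12}+\Omega^{-\frac12-\frac\delta8}+\big(\Omega^{-\frac\delta4}+\eta^p\big)\sigma(\Omega/\kappa).
\]
Let $\Omega_j=\kappa^{-j}\Lambda$ and $x_j=\Omega_j^{1/2}\sigma(\Omega_j)$, and let $j_*$ be the largest integer with $\Omega_{j_*}\geq K^3$. For large $K$ we have shown that
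\[
x_j\leq C\eta^2+C\eta^px_{j+1},\qquad 0\leq j<j_* .
\]
By Lemma \ref{analytic}, $x_{j_*}\lesssim K^3$. Take $\eta$ so small that $C\eta^p\leq\kappa^{-4}$. Since $\kappa^{j_*}>K/\kappa$, iteration yields $x_0+x_1\lesssim\eta^2+K^{-1}\lesssim\eta^2$.

This proves the bound on $\|B\|_{Y_\Lambda}$ and the first two bounds in \eqref{Z}. The third follows from $Z=B+\Pi_{\leq\Lambda}Z$ and Bernstein's inequality in time, which gives $\|\Pi_{\leq\Lambda}Z\|_{L^qX}\lesssim\Lambda^{1/2}\|Z\|_{L^2X}$.

Finally, take $\Omega=\Lambda$ in \eqref{rec}. On $J$ we have $\|f(U)-f(A)\|_{X'}\lesssim\|Z\|_X+\|Z\|_X^{p+1}$. Both $\|H_\Lambda\|_{L^{q/2}X'}$ and $\|Z\|_{L^{q/2}X}$ are $O(1)$, because $2<q/2<q$. By \eqref{str2} and \eqref{g2},
\[
\|B\|_{L^qX}\lesssim\eta^2+\Lambda^{\frac1q-\frac\delta4}+\eta^{p+1}\lesssim\eta^2 ,
\]
where we used $\frac1q=\frac\delta{4p}<\frac\delta4$.
\end{proof}

\subsection{The energy increment}

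\begin{lemma}\label{energy}
For $t_1\in J$ we have $|E(W(t_1))-E(W(0))|\lesssim K^{-\delta/2}+\eta^{p+3}$.
\end{lemma}

\begin{proof}
Write $\Pi=\Pi_{\leq\Lambda}$ and $A=A_{\Lambda/\kappa}$. Then $U=A+Z$, $W=A+\Pi Z$ and $\Pi f(A)=f(A)$. The function $W$ belongs to $C^1(\R;H^2)$ and solves $W_t=i\Delta^2W+i\Pi F$. Hence
\[
\frac d{dt}E(W)=\re\langle f(W)-\Pi F,W_t\rangle .
\]
Let $f'(A)$ be the real-linear derivative of $f$ at $A$, and put $\mathcal R(v)=f(A+v)-f(A)-f'(A)v$. Then
\[
f(W)-\Pi F=\big[\mathcal R(\Pi Z)-\Pi\mathcal R(Z)\big]+\Pi\big(\one_{J^c}f(U)\big)+\mathcal C,
\]
where
\[
\mathcal C=f'(A)\Pi Z-\Pi\big(f'(A)Z\big)=\Pi_{>\Lambda}\big(f'(A)Z\big)-f'(A)\Pi_{>\Lambda}Z .
\]
By Lemma \ref{low},
\begin{equation}\label{Wt}
\|W_t\|_{L^\infty X}+\|A_t\|_{L^\infty X}\lesssim\eta K^{4-\frac\delta2}.
\end{equation}

{\bf The higher-order terms and the boundary term.} For $x\geq0$ we have $x^{p+1}\leq x^2+K^{\delta/2}x^{p+2}$. By \eqref{exps} and \eqref{Z},
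\begin{align}
\int_\R\big(\|Z\|_X^2+\|Z\|_X^{p+1}\big)dt&\lesssim\|Z\|_{L^2X}^2+K^{\frac\delta2}\|Z\|_{L^{q_0}X}^2\|Z\|_{L^qX}^p\notag\\
&\lesssim K^{-4-\delta}+\eta^{p+2}K^{-4+\frac\delta2}.\label{Zint}
\end{align}
The same bound holds for $\Pi Z$. We have
\[
\|\mathcal R(v)\|_{X'}\lesssim\rho^{p-1}\|v\|_X^2+\|v\|_X^{p+1},\qquad \|f(U)\|_{X'}\lesssim\rho^{p+1}+\|Z\|_X^{p+1}.
\]
For $s\notin J$ we have $\int_J|\psi_\Lambda(t-s)|dt\lesssim\langle\Lambda\dist(s,J)\rangle^{-n}$, and this factor absorbs the powers of $\rho(s)$. It follows that
\[
\int_J\Big(\|\mathcal R(\Pi Z)-\Pi\mathcal R(Z)\|_{X'}+\big\|\Pi\big(\one_{J^c}f(U)\big)\big\|_{X'}\Big)dt\lesssim K^{-4}+\eta^{p+2}K^{-4+\frac\delta2}.
\]
By \eqref{Wt}, these terms contribute $O(K^{-\delta/2}+\eta^{p+3})$.

{\bf The linear term.} By \eqref{Z},
\begin{equation}\label{C}
\|\rho^{-p}\mathcal C\|_{L^2X'}\lesssim\|Z\|_{L^2X}\lesssim K^{-2-\frac\delta2}.
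\end{equation}
Split $W_t=A_t+\partial_t\Pi Z$. Since $\|\partial_t\Pi Z\|_{L^2X}\lesssim\Lambda\|Z\|_{L^2X}$, the second part contributes $O(K^{-\delta})$.

It remains to integrate $\phi(t)=\re\langle\mathcal C(t),A_t(t)\rangle$, and here we use oscillation. By the second formula for $\mathcal C$, its spectrum lies in $\{|\tau|\geq\Lambda-2p\Lambda/\kappa\}$. The spectrum of $A_t$ lies in $\{|\tau|\leq2\Lambda/\kappa\}$. Thus $\phi$ has spectrum in $\{|\tau|\geq3\Lambda/4\}$, and
\[
\int_0^{t_1}\phi\,dt=\int_\R\phi\;\Pi_{>\Lambda/4}\one_{[0,t_1]}\,dt .
\]
Since $|\Pi_{>\Lambda/4}\one_{[0,t_1]}(t)|\lesssim\langle\Lambda t\rangle^{-n}+\langle\Lambda(t-t_1)\rangle^{-n}$, the Cauchy--Schwarz inequality, \eqref{Wt} and \eqref{C} give
\[
\Big|\int_0^{t_1}\phi\,dt\Big|\lesssim\Lambda^{-\frac12}K^{-2-\frac\delta2}K^{4-\frac\delta2}=K^{-\delta}.\qedhere
\]
\end{proof}

\noindent{\bf The proof of Proposition \ref{boot}:} Lemmas \ref{low} and \ref{energy} give $\sup_JE(W)\lesssim\eta^4$ for large $K$. Lemma \ref{high} bounds the other two terms of $\mathcal N(T)$ by $C\eta^2$. This proves the proposition, and with it Theorem \ref{long}.\qed

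\section{Appendix}

We prove Lemma \ref{bounded} for $(d,p)=(3,4)$, where $k$ just fails to be integrable. The argument combines the dyadic decomposition of \cite{KT} with the use of weak Lebesgue spaces for bounded sources, as in Meyer \cite{Me}.

By \eqref{m1}, $\cM_1$ maps $L^\infty X'$ to $L^\infty(L^2\cap X)\subset L^\infty\cX$. By \eqref{split}, it remains to sum the operators $GP_M$ over dyadic $M>1$. Since $\cY\subset L^{7/6}$, \eqref{disp} gives
\[
\|GP_MH\|_{L^\infty L^7}\lesssim M^{-\frac{13}7}\|H\|_{L^\infty\cY}.
\]
As $L^{5,\infty}\cap L^7\subset L^6$, it suffices to show that
\begin{equation}\label{weak}
\|GP_MH(t)\|_{L^{5,\infty}}\lesssim M^{-2}\|H\|_{L^\infty L^{15/13,\infty}}.
\end{equation}
By scaling and translation we may assume that $M=1$, that $t=0$, and that the norm on the right equals $1$.

For $j\in\mathbb Z$, let $T_jH=\int_{2^j}^{2^{j+1}}S(s)P_1H(-s)\,ds$. The estimate
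\[
\|T_jH\|_{L^a}\lesssim2^{j(\frac32(\frac1a+\frac1b)-1)}\|H\|_{L^2L^{b'}}
\]
holds at $(\frac1a,\frac1b)=(0,0)$ by \eqref{disp}, at $(\frac12,\frac16)$ by the dual of \eqref{str3}, and at $(\frac12,\frac12)$ by unitarity. By interpolation it holds on the triangle with these vertices. This triangle contains the four points
\[
\Big(\frac1a,\frac1b\Big)=\Big(\frac15+\epsilon_1,\frac2{15}+\epsilon_2\Big),\qquad \epsilon_1,\epsilon_2\in\Big\{\pm\frac1{100}\Big\}.
\]
At these points, H\"older's inequality in time gives $\|T_jH\|_{L^a}\lesssim2^{\frac32j(\epsilon_1+\epsilon_2)}\|H\|_{L^\infty L^{b'}}$.

Decompose $H=\sum_{l\in\mathbb Z}H_l$ with $H_l=H\one_{2^l\leq|H|<2^{l+1}}$. Then $\|H_l\|_{L^\infty L^{b'}}\lesssim2^{\frac{15}{13}l\epsilon_2}$. For any set $\mathsf E\subset\R^3$ of finite positive measure,
\[
\int_{\mathsf E}|T_jH_l|\,dx\lesssim|\mathsf E|^{\frac45}\big(2^{\frac32j}/|\mathsf E|\big)^{\epsilon_1}\big(2^{\frac32j+\frac{15}{13}l}\big)^{\epsilon_2}.
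\]
For each $(j,l)$, choose the signs of $\epsilon_1$ and $\epsilon_2$ so that the last two factors are at most $1$. Summing in $l$ and then in $j$, we obtain $\int_{\mathsf E}|GP_1H(0)|\,dx\lesssim|\mathsf E|^{4/5}$. This is \eqref{weak}.\qed

\end{document}
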